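\documentclass[11pt,letterpaper,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\RSA}{\textsc{rsa}}

\begin{document}
\title{The mean-field law and its clustering correction for\\ random sequential adsorption in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
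\maketitle

\begin{abstract}
In random sequential adsorption, congruent spheres are proposed one after another at random positions in $d$-dimensional space, and each is kept if it overlaps no sphere kept before. Dhara, van Leeuwaarden and Mukherjee computed the fraction of accepted spheres in a clustered random graph model, and proposed it as an approximation for the Euclidean process. We analyze the Euclidean process itself in high dimensions. If an attempt overlaps on average $c$ other attempts, we prove that the accepted fraction is $\log(1+c)/c$ minus an explicit multiple of the clustering coefficient, with an error exponentially smaller than this correction. The result is uniform in $c$ up to $d^{(1/2-o(1))d}$, and we obtain the variance in the same range. It follows that the saturation density is at least $(1-o(1))\,d\log d/2^{d+1}$. The main tool is a Poincar\'e inequality for the adsorption process, derived from a Bochner identity.
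\end{abstract}

\section{Introduction}

Random sequential adsorption (\RSA) is the simplest random procedure for packing spheres, and a standard model for irreversible deposition. Spheres of radius $r$ are proposed at independent uniform positions. A proposal is accepted if it is disjoint from all spheres accepted so far, and accepted spheres never move. Joining two proposed centers whenever their distance is at most $2r$ produces a random geometric graph, in which the accepted centers form the random greedy independent set.

We work in the setting of Dhara, van Leeuwaarden and Mukherjee~\cite{DLM}. There are $n$ attempts on the $d$-dimensional unit torus, and $r$ is chosen so that a ball of radius $2r$ has volume $c/n$. The \emph{density} $c$ is thus the limiting average degree of the graph. Let $J_n(c,d)$ be the fraction of accepted attempts, and put
\[
J(c,d)=\lim_{n\to\infty}\E J_n(c,d),\qquad \phi_d=\lim_{c\to\infty}2^{-d}\,cJ(c,d).
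\]
The first quantity is the \emph{jamming fraction}. The accepted spheres cover a proportion $2^{-d}cJ(c,d)$ of space, which increases with $c$ to the \emph{saturation density} $\phi_d$.

Laws of large numbers and central limit theorems are known both for finite $c$ and at saturation~\cite{PY,SPY}, but they do not evaluate the limits. On the Erd\H{o}s--R\'enyi graph the jamming fraction is $\log(1+c)/c$~\cite{McD}. For fixed $c$ the geometric graph becomes locally tree-like as $d\to\infty$, so local convergence~\cite{KMMS} leads to the same value. The main theorem of~\cite{DLM} gives the jamming fraction $J^\star(c,\alpha)$ of a random graph with a clustering parameter $\alpha$. Supported by simulations, that paper proposes $J(c,d)\approx J^\star(c,\alpha_d)$, where the \emph{clustering coefficient} $\alpha_d$ is the probability that two independent uniform points of a unit ball are within distance one.

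Less is known for large $c$. Every saturated packing has density at least $2^{-d}$. Simulations and heuristic arguments have suggested that $2^d\phi_d$ grows like $d$~\cite{TUS} or like $d\log d$; see~\cite{ZT}. The analysis of the greedy algorithm by Bennett and Bohman~\cite{BB} needs codegrees that are smaller than the degree by a power of the degree, which here confines it to $c=\e^{O(d)}$. Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} constructed packings of density $(1-o(1))d\log d/2^{d+1}$ by a different random process, which discards irregular points and adds artificial edges after every round to keep the graph regular. As noted in~\cite{IZ}, their theorem leaves the density of ordinary \RSA{} undetermined. (Denser packings, of lattice type, were since found by Klartag~\cite{Kl}.)

In this paper we determine $J(c,d)$ in high dimensions, including the first correction to the mean-field value, for all $c$ up to $d^{(1/2-o(1))d}$. This replaces the approximation of~\cite{DLM} by a theorem about the geometric graph, and shows that unmodified \RSA{} attains the density of~\cite{CJMS}. We do not prove a matching upper bound on $\phi_d$.

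Section~\ref{sec:model} describes \RSA{} through its available region, and Section~\ref{sec:results} states the results. The proofs occupy Sections~\ref{sec:proof}--\ref{sec:cover}. Section~\ref{sec:discussion} discusses what remains open.

\section{The available region}\label{sec:model}

Rescale lengths so that $2r=1$, and normalize volume so that a ball of radius one has volume one. We write $|S|$ and $\mathrm{d}x$ for this measure, $B(x,\rho)$ for a closed ball, and $B_x=B(x,1)$. The torus now has volume $\Omega=n/c$. Let the attempts form a Poisson process in space and time with intensity $\e^t\dif x\dif t$. At time
\[
\tau=\log(1+c)
\]
the number of attempts is then Poisson with mean $n$. Let $\eta_t$ be the set of centers accepted by time $t$, and $N_t$ its cardinality.

For a finite configuration $\eta$, define the \emph{available region} and its rescaled indicator by
\[
A(\eta)=\Big(\bigcup_{z\in\eta}B_z\Big)^{\mathsf c},\qquad u_t=\e^t\1_{A(\eta)},\qquad u_t(S)=\int_Su_t(x)\dif x .
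\]
Unless stated otherwise, $u_t$ is evaluated at $\eta=\eta_t$. Put $D_zf(\eta)=f(\eta\cup\{z\})-f(\eta)$. Then $(\eta_t)$ is a Markov jump process with bounded rates on bounded time intervals. Its generator and squared gradient are
\begin{equation}\label{eq:gen}
\cL_tf=\int u_t(z)D_zf\dif z,\qquad \Gamma_tf=\int u_t(z)(D_zf)^2\dif z .
\end{equation}

The mean-field picture is that $u_t(B_x)\approx1$ at all available points $x$. This is delicate, because $u_t$ lives on a proportion of space of about $\e^{-t}$, and we need $t$ of order $d\log d$. A direct Gr\"onwall estimate multiplies errors by $\e^t$, whereas the errors are only exponentially small in $d$.

We avoid this loss by the $\Gamma_2$ method of Bakry and \'Emery~\cite{BE}. Bochner identities for reversible particle systems were developed in~\cite{BCDP,KKO}. Recently G\"obel et al.~\cite{GJ} used a spectral criterion of this kind to sample the equilibrium hard-sphere model at densities of order $d2^{-d}$. We derive an identity of the same type for the irreversible process~\eqref{eq:gen}. The curvature in it is random, since it depends on the current available region, and so it has to be controlled together with the process.

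\section{Main results}\label{sec:results}

Throughout, $d$ is larger than an absolute constant, all implied constants are absolute, and
\begin{equation}\label{eq:cd}
c_d=\Big(\frac{d}{5000\log d}\Big)^{d/2}-1,\qquad T=\log(1+c_d)=\big(\tfrac12-o(1)\big)d\log d .
\end{equation}

\subsection{Limiting jamming fraction}

\begin{theorem}[Corrected mean-field law]\label{th:mean}
Uniformly for $0<c\le c_d$, with $\tau=\log(1+c)$,
\begin{equation}\label{eq:main}
cJ(c,d)=\tau-\big(1+O(0.94^d)\big)\,\alpha_d\Big(\frac{\tau^2}{2}-\tau+1-\e^{-\tau}\Big).
\end{equation}
\end{theorem}

Since $\alpha_d=(\sqrt3/2)^{d+o(d)}$, the mean-field value $\log(1+c)/c$ has exponentially small relative error in the whole range. The correction has a simple meaning. Two adjacent points share on average a fraction $\alpha_d$ of their potential blockers, so by time $s$ their chance of both being available exceeds the independent value by a factor of about $1+\alpha_ds$. The available region is therefore consumed slightly faster, and the accumulated loss is $\int_0^\tau(1-\e^{s-\tau})\alpha_ds\dif s$.

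Taking $c=c_d$, and using $\log5000<9$, gives the following bound.

\begin{corollary}\label{cor:sat}
The saturation density of \RSA{} satisfies
\[
\phi_d\ge\frac{d\,(\log d-\log\log d-9)}{2^{d+1}} .
\]
\end{corollary}

Theorem~\ref{th:mean} also tests the approximation of~\cite{DLM}. There $J^\star(c,\alpha)$ is the solution $t$ of
\[
\int_0^t\e^{(1-\alpha)cs}\big(1-(1+\alpha c)s\big)^{-1+1/(1+\alpha c)}\dif s=1 .
\]
For fixed $c$, implicit differentiation at $\alpha=0$ gives $J^\star(c,\alpha)=\tau/c-b(c)\alpha+o(\alpha)$, where
\[
b(c)=\frac{c}{1+c}\int_0^{\tau/c}\e^{cs}\big(-\log(1-s)-s\big)\dif s .
\]
Thus $b(c)\sim c/2$ as $c\to0$ and $b(c)\sim\tau^2/(2c^2)$ as $c\to\infty$. By~\eqref{eq:main}, the true coefficient behaves like $c^2/6$ and $\tau^2/(2c)$, respectively. The clustered random graph therefore predicts the correct sign and order of the correction as $d\to\infty$, but not its coefficient.

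\subsection{Fluctuations of the jamming fraction}

Let $V(c,d)=\lim_{n\to\infty}\Var(N_\tau)/n$. This is the scaled variance of the number of accepted spheres when the number of attempts is Poisson with mean $n$.

\begin{theorem}[Limiting variance]\label{th:var}
Uniformly for $0<c\le c_d$,
\[
V(c,d)=\big(1+O(0.91^d)\big)\frac{2+c}{2(1+c)^2}.
\]
\end{theorem}

For large $c$ in this range the variance-to-mean ratio is about $1/(2\log c)$, which quantifies the sub-Poissonian behavior discussed in~\cite{DLM}.

\subsection{Distance from saturation}

At density $c_d$ the packing is close to saturated in the following geometric sense.

\begin{theorem}[Covering radius]\label{th:cover}
Let $c=c_d$ and let $n$ be sufficiently large. With probability at least $1-(\log d)^{-d}$, every point of $B_0$ is within distance
\[
1+\frac{16\log\log d}{d\log d}
\]
of a center in $\eta_T$.
\end{theorem}

So, apart from very rare locations, there is no room left for a sphere whose volume exceeds that of the deposited spheres by a suitable factor $1+o(1)$.

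\section{Proof of Theorem~\ref{th:mean}}\label{sec:proof}

We first pass to a torus of fixed size. We then call a configuration regular if its available region is evenly spread, and show that the adjacency operator of such a region is almost positive semidefinite. By the Bochner identity, regularity up to time $t-1$ gives a Poincar\'e inequality at time $t$, and this in turn gives regularity at time $t$. Once regularity is known up to time $T$, the theorem follows from a martingale decomposition.

\medskip\noindent{\bf Notation.}
The letter $C$ denotes absolute constants, and
\[
\varepsilon=0.9^d,\qquad\delta=d^{-6},\qquad\beta=4^{-d},\qquad\Lambda=\e^{d^3},\qquad t^-=\max\{t-1,0\}.
\]
We write $K$ both for the kernel $\1\{\|x-y\|\le1\}$ and for its integral operator, so that $Ku_t(x)=u_t(B_x)$. The inner products of $L^2(\mathrm{d}x)$ and $L^2(u\dif x)$ are $\langle\cdot,\cdot\rangle$ and $\langle\cdot,\cdot\rangle_u$. Finally, $\gamma(\rho)=|B_x\cap B_y|$ for $\|x-y\|=\rho$; this function is nonincreasing.

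\subsection{Reduction to a fixed torus}

\begin{lemma}\label{lem:torus}
Let $c\le c_d$. The limits $J(c,d)$ and $V(c,d)$ exist. On the torus of side $d^d$, the quantities $\E N_\tau/\Omega$ and $\Var(N_\tau)/\Omega$ differ from $cJ(c,d)$ and $cV(c,d)$, respectively, by at most $\min\{c,1\}^3\e^{-d^2}$.
\end{lemma}

\begin{proof}
A \emph{chain} of length $j$ from $x$ is a sequence of attempts $z_1,\dots,z_j$ with decreasing arrival times in $[0,\tau]$, such that $z_1\in B_x$ and $z_{i+1}\in B_{z_i}$. The expected number of these is $c^j/j!$. The attempts in $B(x,j)$ determine whether such a chain exists. If none exists, they also determine the availability of $x$ up to time $\tau$.

Let $\Phi(t)=\PP(0\in A(\eta_t))$. The Mecke formula~\cite[Chapter~4]{LP} gives
\[
\frac{\E N_\tau}{\Omega}=\int_0^\tau\Phi(t)\e^t\dif t,\qquad
\frac{\Var(N_\tau)}{\Omega}=\frac{\E N_\tau}{\Omega}+\int_0^\tau\!\!\int_0^\tau\!\!\int\Psi(x,s,t)\,\e^{s+t}\dif x\dif s\dif t .
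\]
Here $\Psi(x,s,t)+\Phi(s)\Phi(t)$ is the probability that two added attempts $(0,s)$ and $(x,t)$ are both accepted.

Compare two tori of sides at least $10k$. The values of $\Phi$ differ by at most $c^k/k!$, and for $\|x\|\le3k$ those of $\Psi$ differ by at most $4c^k/k!$. For $\|x\|\ge3j$, independence of the attempts in $B(0,j)$ and $B(x,j)$ gives $|\Psi|\le4c^j/j!$. Hence the scaled means and variances differ by at most
\[
C(c+c^2)\sum_{j\ge k}(3j+3)^d\frac{c^j}{j!}.
\]
This tends to zero as $k\to\infty$. For $k=\lfloor d^d/10\rfloor$ it is below the stated bound, because $c\le d^{d/2}$.

Finally, one more attempt at the end changes the number of accepted spheres by at most one. So replacing a Poisson number of attempts by exactly $n$ changes the mean by at most $\sqrt n$.
\end{proof}

From now on the torus has side $d^d$, and all times lie in $[0,T]$. Then $\Omega\le d^{d^2+d}$ and $\e^T\le d^{d/2}$, so any fixed power of $\Omega\e^T$ is at most $\Lambda$.

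\subsection{Regular configurations}

We need some standard facts about balls.

\begin{lemma}\label{lem:geo}
We have $\gamma(\rho)\le(1-\rho^2/4)_+^{d/2}$, and
\[
\frac1d\Big(\frac34\Big)^{d/2}\le\alpha_d\le d\Big(\frac34\Big)^{(d-1)/2},\qquad
\int\gamma(\|x\|)^2\dif x\le2d\Big(\frac{16}{27}\Big)^{(d-1)/2}.
\]
Moreover, $\langle f,Kf\rangle\ge-\delta\langle f,f\rangle$ for all $f\in L^2(\mathrm{d}x)$.
\end{lemma}

\begin{proof}
If $\|x-y\|=\rho\le2$, then $B_x\cap B_y$ lies in the ball of radius $(1-\rho^2/4)^{1/2}$ about the midpoint. Since $\alpha_d=\int_{B_0}\gamma(\|x\|)\dif x$, both displayed upper bounds follow in polar coordinates. The second uses $\max_{\rho\ge0}\rho(1-\rho^2/4)=(16/27)^{1/2}$.

For $\rho=1$ the intersection contains two cones of height $1/2$ over a $(d-1)$-dimensional ball of radius $\sqrt3/2$. As $\alpha_d\ge\gamma(1)$, and the Lebesgue volume of the unit ball decreases with $d$ for $d\ge5$, this gives the lower bound.

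With $\nu=d/2$, the Fourier multiplier of $K$ at a frequency of length $\omega$ is $\nu!\,(2/\omega)^\nu\mathrm{J}_\nu(\omega)$. The Bessel function $\mathrm{J}_\nu$ is positive on $(0,\nu]$ and bounded by one in absolute value~\cite{Wa}. So the multiplier is at least $-\nu!\,(2/\nu)^\nu\ge-C\sqrt d\,(2/\e)^{d/2}\ge-\delta$.
\end{proof}

Let $\cS$ consist of all balls of radius at most two and all intersections $B_x\cap B_y$. A configuration $\eta$ is \emph{regular at time $t$} if
\begin{align}
u_t(S)&\le(1+\delta)|S|+\beta&&\text{for all }S\in\cS,\label{eq:R1}\\
|u_t(B_x)-1|&\le\varepsilon&&\text{for all }x\in A(\eta).\label{eq:R2}
\end{align}
Let $\cR_t$ be the event that $\eta_t$ is regular at time $t$, and put
\[
p(t)=\sup_{s\le t}\PP(\cR_s^{\mathsf c}).
\]
Since $u_0\equiv1$, we have $p(0)=0$.

For $u=u_t$, the \emph{adjacency operator} $\cK f=K(uf)$ is self-adjoint on $L^2(u\dif x)$. By the Schur test, its norm is at most $\sup Ku$.

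\begin{lemma}[Least eigenvalue]\label{lem:spec}
If $\eta$ is regular at time $t$, then $\langle f,\cK f\rangle_u\ge-Cd^{-2}\langle f,f\rangle_u$ for all $f\in L^2(u\dif x)$.
\end{lemma}

\begin{proof}
For kernels $P,Q$, write $(PuQ)(x,y)=\int P(x,z)u(z)Q(z,y)\dif z$, and write $PQ$ when $u$ is replaced by one. The kernel of $\cK^3$ with respect to $u\dif y$ is $M=KuKuK$. We compare it with $K^3$.

Let $W(x,y)=\1\{\|x-y\|\le2\}$. By~\eqref{eq:R1}, $KuK\le(1+\delta)K^2+\beta W$. Applying this twice,
\[
M\le(1+\delta)K(KuK)+\beta\,WuK\le(1+\delta)^2K^3+2\beta\,KW+\beta\,WuK .
\]
Also $Ku\le1+\delta+\beta$ and $Wu\le2^{d+1}$ everywhere. Therefore
\[
\int(M-K^3)_+(x,y)\,u(y)\dif y\le C\delta .
\]
For $x\in A(\eta)$, three applications of~\eqref{eq:R2} give
\[
\int(M-K^3)(x,y)\,u(y)\dif y\ge(1-\varepsilon)^3-(1+\delta+\beta)\ge-C\delta .
\]
Hence $\int|M-K^3|(x,y)u(y)\dif y\le C\delta$ for $x\in A(\eta)$. Since $M-K^3$ is symmetric, the Schur test yields
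\[
\langle f,\cK^3f\rangle_u\ge\langle uf,K^3(uf)\rangle-C\delta\langle f,f\rangle_u .
\]
By Lemma~\ref{lem:geo} and the Cauchy--Schwarz inequality,
\[
\langle uf,K^3(uf)\rangle\ge-\delta\int\big(K(uf)\big)^2\ge-\delta\int Ku\cdot K(uf^2)\ge-2\delta\langle f,f\rangle_u .
\]
Thus $\cK^3\ge-C\delta$, and the spectral theorem gives $\cK\ge-C\delta^{1/3}$.
\end{proof}

\subsection{Bochner identity and Poincar\'e inequality}

Fix $t$ and a bounded measurable function $f$ of the configuration. For $s\le t$, let $F_s(\eta)$ be the expectation of $f(\eta_t)$ for the process started from $\eta$ at time $s$. Then $(\partial_s+\cL_s)F_s=0$.

\begin{lemma}[Bochner identity]\label{lem:bochner}
Put $u=u_s$, $\xi(z)=D_zF_s$ and $H(y,z)=D_yD_zF_s$. At every configuration,
\begin{align*}
(\partial_s+\cL_s)\Gamma_sF_s={}&\langle\xi,(1-Ku)\xi\rangle_u+2\langle\xi,\cK\xi\rangle_u\\
&+\iint\big(1-K(y,z)\big)H(y,z)^2u(y)u(z)\dif y\dif z .
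\end{align*}
\end{lemma}

\begin{proof}
Abbreviate $K=K(y,z)$ and $H=H(y,z)=H(z,y)$. Adding a center at $z$ turns $u(y)$ into $(1-K)u(y)$ and $\xi(y)$ into $\xi(y)+H$. Hence
\[
\partial_s\xi(z)=-D_z\cL_sF_s=\int\big[K\xi(y)-(1-K)H\big]u(y)\dif y .
\]
Since $\partial_su=u$ and $\Gamma_sF_s=\langle\xi,\xi\rangle_u$, it follows that
\[
\partial_s\Gamma_sF_s=\langle\xi,\xi\rangle_u+2\langle\xi,\cK\xi\rangle_u-2\iint(1-K)\xi(z)H\,u(y)u(z)\dif y\dif z .
\]
Adding a center at $y$ instead, we find
\begin{align*}
\cL_s\Gamma_sF_s&=\iint\big[(1-K)(\xi(z)+H)^2-\xi(z)^2\big]u(y)u(z)\dif y\dif z\\
&=-\langle\xi,(Ku)\xi\rangle_u+\iint(1-K)\big(2\xi(z)H+H^2\big)u(y)u(z)\dif y\dif z .
\end{align*}
In the sum of the two expressions, the terms linear in $H$ cancel.
\end{proof}

\begin{proposition}[Poincar\'e inequality]\label{prop:poincare}
For $t\le T$ and bounded measurable $f$,
\[
\Var f(\eta_t)\le Ct\Big(\E\big[\1_{\cR_{t^-}}\Gamma_tf(\eta_t)\big]+\Lambda\|f\|_\infty^2\,p(t^-)\Big).
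\]
\end{proposition}

\begin{proof}
Assume $\|f\|_\infty=1$, and let $g(s)=\E\,\Gamma_sF_s(\eta_s)$. Since $(\partial_s+\cL_s)F_s^2=\Gamma_sF_s$, we have $\Var f(\eta_t)=\int_0^tg(s)\dif s$. By Lemma~\ref{lem:bochner},
\[
g'(s)\ge\E\langle\xi,Q_s\xi\rangle_u,\qquad Q_s=1-Ku_s+2\cK,
\]
where $1-Ku_s$ acts by multiplication. There are three lower bounds on $Q_s$.
\begin{itemize}
\item If $s\le t^-$ and $\cR_s$ holds, then $Q_s\ge-Cd^{-2}$, by~\eqref{eq:R2} and Lemma~\ref{lem:spec}.
\item If $t^-<s\le t$ and $\cR_{t^-}$ holds, then $u_s\le\e\,u_{t^-}$, because the available region shrinks. So $Ku_s\le3$ and $Q_s\ge-8$.
\item In all cases $Q_s\ge-3\e^T$, and $\langle\xi,\xi\rangle_u\le4\e^T\Omega$.
\end{itemize}
Therefore $g'(s)\ge-a(s)g(s)-12\e^{2T}\Omega\,p(t^-)$, with $a\ge0$ and $\int_0^ta\le CTd^{-2}+8\le C$. Integrating from $s$ to $t$ gives $g(s)\le C\big(g(t)+\Lambda p(t^-)\big)$. Finally, $g(t)=\E\,\Gamma_tf(\eta_t)$, and the event $\cR_{t^-}^{\mathsf c}$ contributes at most $\Lambda p(t^-)$ to this expectation.
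\end{proof}

A Poincar\'e inequality gives exponential tails, by the argument of Gromov and Milman~\cite{GM}. We need a version that tolerates large jumps caused by centers in a small set $U$.

\begin{lemma}[Concentration]\label{lem:conc}
Suppose that $p(t^-)\le\e^{-d^4}$. Let $G$ be measurable with $|G|\le\Lambda$, let $U$ be a measurable, possibly empty, subset of the torus, and let $\sigma\ge1/\Lambda$. Assume that on $\cR_{t^-}$ the configuration $\eta_t$ satisfies
\[
\Gamma_tG\le\sigma^2,\qquad u_t(U)\le d^{-2},\qquad D_zG\le\sigma\quad\text{for all }z\notin U .
\]
Then
\[
\PP\big(\eta_t\cap U=\emptyset,\ G(\eta_t)>\E G(\eta_t)+2d^6\sigma\big)\le\e^{-d^5}+\Lambda^2p(t^-).
\]
\end{lemma}

\begin{proof}
All functions are evaluated at $\eta_t$. Put $h=d\sigma$, $E=\{\eta\cap U=\emptyset\}$ and $q(a)=\PP(E,\,G>a)$. Proposition~\ref{prop:poincare} gives $\Var G\le h^2/2$. Hence $\PP(G\le a)\ge1/2$ whenever $a\ge\E G+h$. For such $a$ let
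\[
f=\1_E\min\{(G-a)_+/h,\,1\}.
\]
Then $\Var f\ge\PP(f=0)\PP(f=1)\ge q(a+h)/2$.

Now work on $\cR_{t^-}$. If $E$ fails or $G\le a-h$, then $f$ vanishes both before and after a center is added, so $\Gamma_tf=0$. Otherwise $\Gamma_tf\le\sigma^2/h^2+u_t(U)\le2d^{-2}$. Since $T\le d\log d$, Proposition~\ref{prop:poincare} yields
\[
q(a+h)\le CT\big(d^{-2}q(a-h)+\Lambda p(t^-)\big)\le\e^{-1}q(a-h)+\tfrac12\Lambda^2p(t^-).
\]
Apply this with $a=\E G+(2j-1)h$ for $j=1,\dots,d^5$.
\end{proof}

\subsection{Persistence of regularity}

Let $m(t)=\E u_t(0)$. By translation invariance, $\E u_t(S)=m(t)|S|$.

\begin{proposition}\label{prop:regular}
We have $p(T)\le\e^{-d^4}$, and $|m(t)-1|\le\varepsilon/4$ for all $t\le T$.
\end{proposition}

The proof uses two gradient bounds. Note that $D_zu_t(S)=-u_t(S\cap B_z)$, and that on $\cR_{t^-}$
\begin{equation}\label{eq:three}
u_t(S)\le\e\,u_{t^-}(S)\le3(|S|+\beta)\qquad\text{for all }S\in\cS .
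\end{equation}

\begin{claim}\label{cl:one}
On $\cR_{t^-}$, every $S\in\cS$ satisfies $\Gamma_tu_t(S)\le36\,d^{-25}(|S|+\beta)^2$.
\end{claim}

\begin{proof}
By Fubini's theorem,
\[
\Gamma_tu_t(S)=\int_S\int_Su_t(B_x\cap B_y)\,u_t(x)u_t(y)\dif x\dif y .
\]
We split the integral at distance $\ell=(200\log d/d)^{1/2}$; a similar scale appears in~\cite{CJMS}. By Lemma~\ref{lem:geo}, $\gamma(\ell)\le d^{-25}$. By the choice of $T$ in~\eqref{eq:cd},
\[
u_t(B(x,\ell))\le\e^T\ell^d=5^{-d}.
\]
Using~\eqref{eq:three}, pairs with $\|x-y\|\le\ell$ contribute at most $18\cdot5^{-d}(|S|+\beta)$. The other pairs contribute at most $27(d^{-25}+\beta)(|S|+\beta)^2$. The claim follows since $5^{-d}\le0.8^d(|S|+\beta)$.
\end{proof}

\begin{claim}\label{cl:two}
On $\cR_{t^-}$, every $x$ satisfies $\Gamma_tu_t(B_x)\le0.78^d$, and $|D_zu_t(B_x)|\le0.895^d$ for $z\notin B(x,0.9)$.
\end{claim}

\begin{proof}
By~\eqref{eq:three}, $|D_zu_t(B_x)|\le3(\gamma(\|z-x\|)+\beta)$, and $D_zu_t(B_x)$ vanishes for $z\notin B(x,2)$. The second assertion follows from $\gamma(0.9)\le0.7975^{d/2}\le0.894^d$.

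The function $z\mapsto\gamma(\|z-x\|)^2$ is an average of indicators of balls of radius at most two. Applying~\eqref{eq:three} to these balls gives
\[
\Gamma_tu_t(B_x)\le C\Big(\int\gamma(\|z\|)^2\dif z+\beta+2^d\beta^2\Big).
\]
Now use Lemma~\ref{lem:geo} and $(16/27)^{1/2}<0.77$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Fix $t\le T$, suppose that $p(t^-)\le\e^{-d^4}$, and put $\theta=\e^{-d^5}+\Lambda^2p(t^-)$. Let $s\le t$. By Claim~\ref{cl:two} and~\eqref{eq:three}, Lemma~\ref{lem:conc} applies at time $s$ to $G=\pm u_s(B_x)$, with $U=B(x,0.9)$ and $\sigma=0.895^d$. It gives
\begin{equation}\label{eq:deg}
\PP\big(\eta_s\cap B(x,0.9)=\emptyset,\ |u_s(B_x)-m(s)|>\varepsilon/8\big)\le2\theta .
\end{equation}
By~\eqref{eq:gen}, $m'(s)=m(s)-\E[u_s(0)u_s(B_0)]$. If $u_s(0)\ne0$, then $B_0$ contains no center. So~\eqref{eq:deg} implies
\[
|m'-m(1-m)|\le m\varepsilon/8+2\e^{2T}\theta\le m\varepsilon/8+1/\Lambda\qquad\text{on }[0,t].
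\]
In particular $m'<0$ when $m=1+\varepsilon/4$, and $m'>0$ when $m=1-\varepsilon/4$. As $m(0)=1$, we obtain $|m-1|\le\varepsilon/4$ on $[0,t]$.

For $S\in\cS$, the function $G=u_s(S)$ can only decrease when a center is added. By Claim~\ref{cl:one}, Lemma~\ref{lem:conc} applies with $U=\emptyset$ and $\sigma=6d^{-25/2}(|S|+\beta)$. Hence
\begin{equation}\label{eq:upper}
\PP\big(u_s(S)>|S|+\tfrac{\delta}{2}(|S|+\beta)\big)\le\theta .
\end{equation}

Choose a $d^{-d}$-dense set of at most $d^{3d^2}$ \emph{net points} in the torus. Let $\cS_0$ consist of the members of $\cS$ whose centers are net points and whose radii are multiples of $d^{-d}$. There are at most $\Lambda$ of them. Each $S\in\cS$ differs from some member of $\cS_0$ by a set of volume at most $3^dd^{-d}$, and hence of $u_s$-mass at most $3^dd^{-d/2}=o(\beta)$. Also, if $x\in A(\eta_s)$ and $x'$ is a nearest net point, then $B(x',0.9)$ contains no center.

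Consequently $\cR_s$ holds unless the event in~\eqref{eq:deg} occurs for some net point, or the event in~\eqref{eq:upper} occurs for some $S\in\cS_0$. We have shown that
\[
p(t^-)\le\e^{-d^4}\quad\Longrightarrow\quad p(t)\le3\Lambda\big(\e^{-d^5}+\Lambda^2p(t^-)\big).
\]
Starting from $p(0)=0$, induction on $\lceil t\rceil$ gives $p(t)\le\Lambda^{4\lceil t\rceil}\e^{-d^5}$. This bound stays below $\e^{-d^4}$ for all $t\le T$, because $\lceil T\rceil\le d\log d$, so the induction continues up to time $T$.
\end{proof}

From now on we call a term \emph{negligible} if it is $O(\Lambda^C\e^{-d^4})$. By Proposition~\ref{prop:regular}, the event $\cR_t^{\mathsf c}$ contributes a negligible amount to the mean of any variable bounded by $\Lambda^C$.

\subsection{Martingale decomposition and the correction term}

Define
\begin{gather*}
X_t=\int(u_t-1)\dif x,\qquad Y_t=\langle u_t-1,K(u_t-1)\rangle,\\
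\Delta_t=\iiint K(x,y)K(y,z)K(z,x)\,u_t(x)u_t(y)u_t(z)\dif x\dif y\dif z .
\end{gather*}
Thus $\Delta_t$ is the rescaled volume of triangles in the available region. We have $D_zX_t=-Ku_t(z)$ and
\begin{equation}\label{eq:DY}
D_zY_t=-2\int_{B_z}u_t\,(Ku_t-1)\dif x+\int_{B_z}u_t(x)\,u_t(B_x\cap B_z)\dif x .
\end{equation}
Together with $\partial_tu_t=u_t$, this gives the exact equations
\begin{equation}\label{eq:drift}
(\partial_t+\cL_t)X_t=-X_t-Y_t,\qquad(\partial_t+\cL_t)Y_t=\Delta_t-2\int u_t\,(Ku_t-1)^2\dif x .
\end{equation}
Centers are accepted at total rate $\Omega+X_t$. Let $w(s)=1-\e^{s-\tau}$, so that $w'=w-1$. By~\eqref{eq:drift}, the process $N_s+w(s)X_s$ has drift $\Omega-w(s)Y_s$. It starts at zero, and it jumps by $1-w(s)Ku_{s-}(z)$ when $z$ is accepted. Since $w(\tau)=0$,
\begin{equation}\label{eq:decomp}
N_\tau=\Omega\tau-\int_0^\tau w(s)Y_s\dif s+Z,
\end{equation}
where $Z$ is the terminal value of a mean-zero martingale with these jumps.

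\begin{claim}\label{cl:tri}
Uniformly for $t\le T$, we have $\E\Delta_t=(1+O(0.93^d))\,\alpha_d\Omega$.
\end{claim}

\begin{proof}
Call a triple $x,y,z$ \emph{separated} if its pairwise distances are at least $0.8$. For a separated triple, let $g(t)=\E[u_t(x)u_t(y)u_t(z)]$. Then $g(0)=1$ and
\[
g'(t)=\E\big[u_t(x)u_t(y)u_t(z)\big(3-u_t(B_x\cup B_y\cup B_z)\big)\big].
\]
Suppose that $\cR_t$ holds and that the three points are available. Then each of the three balls has $u_t$-mass within $\varepsilon$ of one, and each pairwise intersection has mass at most $2\cdot0.84^{d/2}+\beta$. So $|g'|\le0.92^dg$ up to a negligible term, and $g(t)=1+O(0.93^d)$.

On $\cR_t$, the triples that are not separated contribute to $\Delta_t$ at most
\[
3\int u_t(x)\,u_t(B(x,0.8))\,u_t(B_x)\dif x\le C\,0.8^d\int u_t\dif x .
\]
Their expected contribution is therefore $O(0.8^d\Omega)$, which is $O(0.93^d\alpha_d\Omega)$ by Lemma~\ref{lem:geo}. This also holds at time zero, where $\Delta_0=\alpha_d\Omega$.
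\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mean}]
By~\eqref{eq:R2} and Lemma~\ref{lem:geo},
\[
\E\int u_t(Ku_t-1)^2\dif x\le C\,0.81^d\,\Omega=O(0.94^d\alpha_d\Omega).
\]
Since $Y_0=0$, equation~\eqref{eq:drift} and Claim~\ref{cl:tri} give $\E Y_s=(1+O(0.94^d))\alpha_d\Omega s$. Now take expectations in~\eqref{eq:decomp}, and note that $w\ge0$ and
\[
\int_0^\tau w(s)\,s\dif s=\frac{\tau^2}{2}-\tau+1-\e^{-\tau}.
\]
This proves~\eqref{eq:main} with $\E N_\tau/\Omega$ in place of $cJ(c,d)$. The last integral is at least $\min\{c,1\}^3/C$, so the error from Lemma~\ref{lem:torus} is absorbed.
\end{proof}

\section{Proof of Theorem~\ref{th:var}}\label{sec:var}

We show that the martingale in~\eqref{eq:decomp} carries almost all of the variance. Put
\[
v=\frac{1-\e^{-2\tau}}{2}=\frac{c(2+c)}{2(1+c)^2},
\]
and note that $v\ge\min\{\tau,1\}/3$. The predictable quadratic variation of the martingale, together with Proposition~\ref{prop:regular}, gives
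\[
\frac{\Var Z}{\Omega}=\int_0^\tau\E\Big[u_s(0)\big(1-w(s)u_s(B_0)\big)^2\Big]\dif s=\int_0^\tau\big(\e^{2(s-\tau)}+O(\varepsilon)\big)\dif s=v+O(\varepsilon\tau).
\]

On $\cR_s$, the first term in~\eqref{eq:DY} is $O(\varepsilon)$ by~\eqref{eq:R2}. Splitting the second at $\|x-z\|=0.9$ bounds it by
\[
2u_s(B(z,0.9))+2\big(2\gamma(0.9)+\beta\big)=O(\varepsilon).
\]
Hence $\E\,\Gamma_sY_s\le C\varepsilon^2\Omega$, and Proposition~\ref{prop:poincare} yields $\Var Y_s\le Cs\,\varepsilon^2\Omega$. By Minkowski's inequality, the integral in~\eqref{eq:decomp} has standard deviation at most $C\varepsilon\tau^{3/2}\sqrt\Omega$. Therefore
\[
\sqrt{\Var(N_\tau)/\Omega}=\sqrt{v+O(\varepsilon\tau)}+O(\varepsilon\tau^{3/2})=\big(1+O(\varepsilon T^{3/2})\big)\sqrt v .
\]
Since $\varepsilon T^{3/2}\le0.91^d$, the theorem follows from Lemma~\ref{lem:torus}.\qed

\section{Proof of Theorem~\ref{th:cover}}\label{sec:cover}

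Put
\[
a=\frac{8\log\log d}{\log d},\qquad R=1+\frac ad,\qquad\varrho=\frac{a}{\sqrt d\,\log d}.
\]
Call a ball \emph{empty} if it contains no accepted center. We first bound the probability that a given ball of radius $R$ is empty. We then show that an empty ball of radius $1+2a/d$ forces many empty balls of radius $R$ nearby. As in Dumer's covering bound~\cite{Du}, the point is that a random displacement of length $\varrho$ changes the distance to a given center by only about $\varrho/\sqrt d$.

\begin{claim}\label{cl:void}
Let $S=B(0,R)$ and $\pi(t)=\PP(\eta_t\cap S=\emptyset)$. Then $\pi(T)\le2\e^{-(1+a)T}$.
\end{claim}

\begin{proof}
We have $1+a\le|S|\le2$. Let $U=B(0,0.9)$. For $z\notin U$, the set $S\cap B_z$ lies in a ball of radius $(R^2-0.9^2/4)^{1/2}\le0.9$. By~\eqref{eq:three} and Claim~\ref{cl:one}, Lemma~\ref{lem:conc} therefore applies to $G=-u_t(S)$ with $\sigma=18d^{-25/2}$. Outside an event of negligible probability, $\eta_t\cap S=\emptyset$ thus implies $u_t(S)\ge1+a-d^{-5}$. Up to a negligible term,
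\[
\pi'(t)=-\E\big[u_t(S)\1\{\eta_t\cap S=\emptyset\}\big]\le-(1+a-d^{-5})\pi(t),
\]
and the claim follows by integration.
\end{proof}

\begin{claim}\label{cl:count}
Outside an event of negligible probability, every ball of radius $\rho\in[1,3/2]$ contains at most $2d^4\rho^d$ points of $\eta_T$.
\end{claim}

\begin{proof}
Let $S\in\cS_0$ be a ball of radius at least one. The number of centers accepted in $S$ at times when $u_{t-}(S)\le2|S|$ is dominated by a Poisson variable of mean $2T|S|$. It exceeds $d^4|S|$ with probability at most $\e^{-d^4}$. The expected number accepted in $S$ at other times is at most $T\e^T|S|\,p(T)$. Take a union bound over $S$, and note that every ball in the statement lies in such an $S$ of at most twice its volume.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cover}]
Suppose that the bound of Claim~\ref{cl:count} holds, and that $B(x,R+a/d)$ is empty at time $T$ for some $x\in B_0$. Let $y=x+\varrho\zeta$, with $\zeta$ uniform in the unit ball. Consider a center $z$ with
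\[
R+ja/d\le\|z-x\|<R+(j+1)a/d,\qquad j\ge1 .
\]
It can lie in $B(y,R)$ only if the component of $\zeta$ in the direction of $z-x$ is at least $ja/(d\varrho)=j\log d/\sqrt d$. A cap of the unit ball at height $h$ lies in a ball of radius $\sqrt{1-h^2}$, so this has probability at most $\e^{-j^2(\log d)^2/2}$. Only $j\le\sqrt d/\log d$ matter, and for such $j$ there are at most $2d^4\e^{(j+2)a}$ centers in the shell. Hence $B(y,R)$ fails to be empty with probability at most
\[
\sum_{j\ge1}2d^4\e^{(j+2)a}\e^{-j^2(\log d)^2/2}\le\frac12 .
\]
So the points $y\in B(0,2)$ for which $B(y,R)$ is empty have volume at least $\varrho^d/2$. By Markov's inequality and Claim~\ref{cl:void}, the probability of this is at most
\[
2^{d+2}\varrho^{-d}\e^{-(1+a)T}\le\exp\big(-(\tfrac32-o(1))\,d\log\log d\big).
\]
Here we used $\log(1/\varrho)\le\frac12\log d+2\log\log d$, $T=\frac d2(\log d-\log\log d)+O(d)$ and $aT=(4-o(1))d\log\log d$.

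This proves the theorem on the torus of side $d^d$, with room to spare. The event depends only on the accepted centers in $B(0,3)$. By the chain argument of Lemma~\ref{lem:torus}, its probability on any larger torus differs by at most $3^dc_d^{k+1}/k!\le\e^{-d^2}$, where $k=\lfloor d^d/10\rfloor$.
\end{proof}

\section{Discussion}\label{sec:discussion}

In high dimensions, \RSA{} follows the mean-field law until the covered volume is $(1-o(1))d\log d/2^{d+1}$. The leading deviation is governed by the clustering coefficient alone. This confirms the principle behind~\cite{DLM}, although with a different dependence on $c$. The process needs no external regularization, because the adjacency operator of the available region has almost no negative spectrum, so that fluctuations are not amplified. The results are asymptotic in $d$, and give no information in the low dimensions where simulations are possible.

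The main open question is whether Corollary~\ref{cor:sat} is asymptotically sharp, that is, whether $\phi_d\sim d\log d/2^{d+1}$. We expect that it is. Heuristically, the available region at time $T$ consists of holes of volume $d^{-d/2+o(d)}$, so there are $d^{o(d)}$ holes per unit volume, and a further $o(d\log d)$ centers per unit volume should destroy them all. Theorem~\ref{th:cover} supports this picture, but it does not bound the number of spheres that fit later with smaller clearance. Our argument stops when a single hole can carry a substantial share of $u_t(B_x)$, since~\eqref{eq:R1} then fails. An upper bound on $\phi_d$ seems to require a separate analysis of this last stage.

\end{document}
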